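# Linearization stability of the Einstein vacuum equations on non-compact Cauchy surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every globally hyperbolic vacuum spacetime of dimension at least four with a non-compact Cauchy surface is linearization stable: each smooth solution of the linearized Einstein equations is tangent to a smooth curve of globally hyperbolic vacuum metrics on the whole manifold. Nothing is assumed about topology, symmetry, asymptotics, the cosmological constant, or the growth of the perturbation. With the classical compact case, this determines all linearization stable globally hyperbolic vacuum spacetimes.

The proof rests on an approximation theorem for the constraint equations, which also realizes formal power series solutions and extends curves of local solutions. Under a sign condition involving only causal Killing fields, we can moreover prescribe the exact solutions near infinity and so preserve completeness of the initial metric. Some condition is needed for this: the flat data on $\mathbb R\times\mathbb T^{n-1}$ are linearization unstable within the class of complete data.

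## 1. Introduction

Perturbation theory in general relativity presumes that a solution of the linearized Einstein equations is the derivative of a family of exact solutions. A background with this property is called *linearization stable*. When the Cauchy surface is compact, Fischer–Marsden [FM], Moncrief [Mo] and Arms–Marsden [AM] showed that a vacuum spacetime is linearization stable exactly when it has no nonzero Killing field. When it is not compact, stability is known on bounded regions [BRS] and for decaying perturbations of backgrounds with specified asymptotics [CBD, CFM, Gi]. To our knowledge, the general non-compact case has remained open.

In this paper, we settle that case. We also study the finer question of what the exact solutions can look like near infinity. There, only *causal* Killing fields can cause an obstruction.

### 1.1. Summary of the main results

Throughout, $n\ge3$ and $\Lambda\in\mathbb R$ are fixed, and $\Sigma$ is a connected $n$-manifold without boundary. A family of tensor fields is *smooth* if it is jointly smooth in the parameters and the point.

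#### 1.1.1. Spacetimes

A Lorentzian metric $\mathbf g$ on $M^{n+1}$ is *vacuum* if $\operatorname{Ric}(\mathbf g)=\frac{2\Lambda}{n-1}\mathbf g$.

**Theorem 1.1** (Linearization stability). *Let $(M,\mathbf g)$ be a smooth globally hyperbolic vacuum spacetime with Cauchy surface $\Sigma$.*

1. **Non-compact case.** *Suppose that $\Sigma$ is not compact. For every smooth solution $\mathbf h$ of the linearized vacuum equations on $M$, there is a smooth family $\mathbf g_\lambda$, $|\lambda|<\epsilon$, of globally hyperbolic vacuum metrics on $M$ with $\mathbf g_0=\mathbf g$ and $\partial_\lambda\mathbf g_\lambda|_{\lambda=0}=\mathbf h$.*
2. **Classification.** *In general, this conclusion fails for some $\mathbf h$ if and only if $\Sigma$ is compact and $\mathbf g$ has a nonzero Killing field.*

Part (1) is the new statement. Part (2) adds the classical compact case.

#### 1.1.2. The constraint equations

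A *data set* on $\Sigma$ is a pair $x=(g,k)$ of a smooth Riemannian metric and a smooth symmetric $2$-tensor. It is *vacuum* if $\Phi(x)=0$, where
$$
\Phi(g,k)=(\mu,J):=\Big(\tfrac12\big(R_g-|k|^2+(\operatorname{tr}k)^2\big)-\Lambda,\ \operatorname{div}k-d\operatorname{tr}k\Big).
$$
We fix a vacuum data set $x_0=(g_0,k_0)$. A compact set $K\subset\Sigma$, possibly empty, is *full* if no component of $\Sigma\setminus K$ is relatively compact. For $q\in\{1,2,\dots,\infty\}$, we write $O(\lambda^q)$ for a smooth family whose $\lambda$-derivatives of order less than $q$ vanish at $\lambda=0$.

**Theorem 1.2** (Approximate curves are close to exact curves). *Let $\Sigma$ be non-compact, let $K$ be full, and let $1\le q\le\infty$. Let $z_0(\lambda)$, $|\lambda|<1$, be a smooth family of data sets such that $z_0(0)=x_0$, $\Phi(z_0)=O(\lambda^q)$, and $\Phi(z_0)=0$ on a fixed neighborhood of $K$. Then there is a smooth family $x(\lambda)$, $|\lambda|<\epsilon$, of vacuum data sets on $\Sigma$ with*
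$$
x(\lambda)=z_0(\lambda)+O(\lambda^q)\ \text{ on }\Sigma,\qquad x(\lambda)=z_0(\lambda)\ \text{ on }K.
$$

Three cases deserve mention.

- **Linearized solutions** ($q=2$). If $(h,\kappa)$ solves the linearized constraints, take $z_0=(g_0\exp(\lambda g_0^{-1}h),\,k_0+\lambda\kappa)$ and $K=\emptyset$.
- **Formal solutions** ($q=\infty$). By Borel's lemma, every formal power series solution starting at $x_0$ is the Taylor series of a curve of exact solutions.
- **Runge property** ($q=1$). A curve of vacuum data through $x_0$, given only near $K$, agrees on $K$ with a global one for small $\lambda$.

#### 1.1.3. Prescribing the solutions near infinity

Let $P=D\Phi(x_0)$. We pair a function and a vector field $Z=(N,X)$ with $f=(\mu,J)$ by
$$
\langle Z,f\rangle=\int \big(N\mu+J(X)\big)\,dV_{g_0}.
$$
Smooth solutions of $P^*Z=0$ are called *Killing initial data* (KIDs). They correspond to Killing fields of the development [Mo]. We call $Z$ *causal* on a set if $N\ge|X|$ there.

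Let $m(s)$, $0\le s<1$, be a smooth family of data sets with $m(0)=x_0$, all vacuum outside a fixed compact set $K_*$. Let $K\supset K_*$ be full, let $E$ be a component of $\Sigma\setminus K$, and let $\chi\in C_c^\infty(\Sigma)$ equal $1$ near $K$. The *charge* of $m$ against a KID $Z$ on $E$ is
$$
\mathfrak c_E(Z):=\big\langle Z,\ P\big((1-\chi)\,m'(0)\big)\big\rangle_E .
$$
The integrand has compact support, and the value does not depend on $\chi$. We introduce the *increasing mass condition*:

> **(IM)** For all such $K$ and $E$, we have $\mathfrak c_E(Z)>0$ for every nonzero causal KID $Z$ on $E$.

**Theorem 1.3** (Prescribed behavior at infinity). *If $m$ satisfies (IM), then the family in Theorem 1.2 can be chosen so that, for each $\lambda$, we have $x(\lambda)=m(|\lambda|^{2/3})$ outside a compact set depending on $\lambda$.*

No condition is imposed on the other KIDs, or on the charges carried by $z_0$.

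### 1.2. Applications: complete initial data

The metrics in Theorem 1.2 may be incomplete even when $g_0$ is complete. Theorem 1.3 removes this defect in many cases. When $\Lambda=0$, a KID near infinity in an end has a *Komar integral*, the flux of the divergence-free field $\nabla N+k_0(X,\cdot)$ through that end.

**Corollary 1.4** (Stability within complete data). *Let $g_0$ be complete and $\Sigma$ non-compact. The family in Theorem 1.2 can be chosen to consist of complete data in each of the following cases.*

1. *No component of the complement of a full set carries a nonzero causal KID. Here each $x(\lambda)$ equals $x_0$ outside a compact set.*
2. *$\Lambda=0$, the manifold $\Sigma$ has finitely many ends, and for each end one of the following holds: every nonzero causal KID near infinity has nonzero Komar integral, or the data near infinity are those of a Euclidean exterior region with $k_0=0$.*

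Case (1) includes non-flat Kasner data on $\mathbb R^n$. Case (2) includes the standard slices of Minkowski, Schwarzschild and subextremal Kerr spacetimes, with perturbations of arbitrary growth. The hypotheses cannot simply be dropped.

**Theorem 1.5** (Instability within complete data). *Let $\Lambda=0$ and $x_0=(dr^2+\gamma,0)$ on $\mathbb R\times\mathbb T^{n-1}$, with $\gamma$ flat. Then $v=(2r\gamma,0)$ satisfies $Pv=0$. If $x(\lambda)=x_0+\lambda v+O(\lambda^2)$ is any smooth family of vacuum data, then $x(\lambda)$ is incomplete for all small $\lambda\ne0$.*

This example has a causal KID, $(1,0)$, with zero Komar integral. We do not claim a necessary and sufficient condition for stability within complete data.

### 1.3. Related works

#### 1.3.1. Linearization stability

Brill–Deser [BD] found the instability of the flat torus. Choquet-Bruhat–Deser [CBD] proved stability of Minkowski space, and asymptotically flat and asymptotically hyperbolic data were treated in [CFM] and [Gi]. These results use weighted spaces and control the decay of the solutions, so they are not contained in ours.

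The closest earlier result is that of Brill–Reula–Schmidt [BRS], who proved stability on finite regions. Such a statement gives a separate curve, on a separate parameter interval, for each region. Theorem 1.2 gives one curve on all of $\Sigma$, whose topology may be infinite. For the linearized equations with sources on general backgrounds, see Hintz [Hi].

#### 1.3.2. Solutions with prescribed support

Localized deformation of the constraints is due to Corvino [Co], Corvino–Schoen [CS] and Chruściel–Delay [CD]. We use it in the form of a Bogovskii-type operator on the whole Sobolev scale, whose finite-rank error can be placed in any open set. Isett–Mao–Oh–Tao [IMOT, Theorems 1.2 and 1.11] construct such operators on star-shaped domains for a large class of equations. Proposition 4.2 is a version for domains in a manifold, and we claim no novelty for it.

#### 1.3.3. Other ideas that we use

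Czimek–Rodnianski [CR] and Mao–Oh–Tao [MOT] used quadratic terms to overcome the linear obstructions to gluing near flat data. The high-frequency limit in Lemma 6.1 is Isaacson's effective stress-energy [Is]. Regular zeros of quadratic maps are a standard tool in control theory; see [AS]. Removing a defect by a self-embedding of an open manifold is a device from the h-principle [Gr]. Theorem 1.5 uses Witten's formula [Wi, PT]. The rigidity behind it goes back, in the time-symmetric case, to Gromov–Lawson [GL]; see also [CLZ] for initial data with arbitrary ends.

### 1.4. Structure of the paper

- Section 2 fixes notation, and Section 3 outlines the argument.
- Section 4 solves the constraints on a compact domain, modulo a finite-dimensional error.
- Sections 5, 6 and 7 prove Theorems 1.2, 1.3 and 1.1, respectively.
- Appendix A proves Corollary 1.4 and Theorem 1.5.

## 2. Preliminaries

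### 2.1. Notation and conventions

Unless stated otherwise, norms, traces and $\nabla$ refer to $g_0$. We write $Q=D^2\Phi(x_0)$. Thus
$$
\Phi\big(x_0+tv+t^2w+O(t^3)\big)=tPv+t^2\big(Pw+\tfrac12Q(v,v)\big)+O(t^3).\tag{2.1}
$$

A *domain* is a compact $n$-dimensional submanifold $D\subset\Sigma$ with smooth, possibly empty, boundary. It need not be connected. We write $H^s_D$ and $C^\infty_D$ for the Sobolev and smooth fields on $\Sigma$ supported in $D$, and $C^\infty(D)$ for the fields on $D$ that are smooth up to the boundary. A linear functional that is continuous on every $H^s_D$ is represented by an element of $C^\infty(D)$. We denote by $\mathcal K(D)\subset C^\infty(D)$ the space of KIDs on $D$.

A non-compact $\Sigma$ has an exhaustion by full sets, and the complement of a full set $K$ has finitely many components. A *shell around $K$* is a domain in $\Sigma\setminus K$ with exactly one component in each component of $\Sigma\setminus K$. Every compact subset of $\Sigma\setminus K$ lies in the interior of a shell.

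### 2.2. Killing initial data

For a variation $(h,\kappa)$, put $H=\frac12(h-g_0\operatorname{tr}h)$ and $\sigma=\kappa-g_0\operatorname{tr}\kappa$. This change of variables is invertible. In coordinates, with indices raised,
$$
P(h,\kappa)=(\partial_i\partial_jH^{ij},\ \partial_j\sigma^{ij})+(\text{terms linear in }h,\ \partial h,\ \kappa).\tag{2.2}
$$

**Lemma 2.1** (Unique continuation). *A KID on a connected domain or connected open set that vanishes on a nonempty open subset vanishes identically.*

*Proof.* The equation $P^*(N,X)=0$ gives $\nabla_{(i}X_{j)}=-N(k_0)_{ij}$ and expresses $\nabla^2N$ linearly in $N,X,\nabla X$. Also, $\nabla^2X$ is a linear combination of derivatives of $\nabla_{(i}X_{j)}$ and curvature terms linear in $X$. Hence $(N,\nabla N,X,\nabla X)$ satisfies a homogeneous linear ODE along every curve. ∎

## 3. A preview of the method

*Step 1: Moving the error.* On a domain $D$, a small error can be removed by a correction supported in $D$, up to a finite-dimensional remainder. The remainder can be placed in any open set that meets each component of $D$.

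*Step 2: Solving near $\lambda=0$.* Moving the error outward repeatedly produces a curve $z(\lambda)$ that is vacuum on each compact set for sufficiently small $\lambda$.

*Step 3: Removing the remainder.* Far out, we cut $z(\lambda)$ off to $x_0$. This leaves an error in finitely many balls. Pulling back by a self-embedding of $\Sigma$ that misses the balls gives an exact solution. As $\lambda\to0$, we move the whole construction to infinity.

*Step 4: Absorbing the remainder.* For Theorem 1.3, we cancel the remainder instead, using gravitational waves of amplitude $t=\lambda^{1/3}$. Their charges have size $t^2$, which dominates those of $z(\lambda)$. Condition (IM) ensures that the required charge can be produced by waves. The waves leave every compact set as $\lambda\to0$, so the fractional power does not affect smoothness.

## 4. Solution operators with prescribed support

### 4.1. The linearized equation

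We use the following result of Costabel–McIntosh [CM, §3] on Bogovskii's operator. Let $U\subset\mathbb R^n$ be bounded, open and convex, and let $\eta\in C_c^\infty(U)$ have integral $1$. There are pseudodifferential operators $B^1,\dots,B^n$ of order $-1$ that preserve support in $\overline U$ and satisfy $\partial_jB^jf=f-\eta\int f$.

**Lemma 4.1** (Local parametrix). *Let $U$ be a bounded convex open set whose closure lies in a chart. There is a pseudodifferential operator $S_U:f\mapsto(h,\kappa)$, with components of orders $-2$ and $-1$, that preserves support in $\overline U$ and for which $PS_U-I$ has order $-1$ on fields supported in $\overline U$.*

*Proof.* Given $f=(\mu,J)$, set
$$
H^{ij}=\tfrac12(B^iB^j+B^jB^i)\mu,\qquad \tau^{ij}=B^jJ^i,\qquad c^{ijl}=B^l(\tau^{ij}-\tau^{ji}).
$$
Modulo smoothing operators, $\partial_i\partial_jH^{ij}=\mu$ and $\partial_j\tau^{ij}=J^i$. Following the Belinfante–Rosenfeld procedure, put
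$$
\tilde\sigma^{ij}=\tau^{ij}-\tfrac12\partial_l\big(c^{ijl}-c^{ilj}-c^{jli}\big).
$$
The bracket is antisymmetric in $j,l$, so $\partial_j\tilde\sigma^{ij}=\partial_j\tau^{ij}$. Moreover, $\tilde\sigma^{ij}-\tilde\sigma^{ji}=\tau^{ij}-\tau^{ji}-\partial_lc^{ijl}$ is smoothing in $f$. Let $\sigma$ be the symmetric part of $\tilde\sigma$, and use (2.2). ∎

**Proposition 4.2** (Solution operator). *Let $D$ be a domain, and let $B\subset D$ be an open subset of $\Sigma$ meeting each component of $D$. Then $\mathcal K(D)$ has a finite basis $Z^A$, and there are $w_A\in C_c^\infty(B)$ with $\langle Z^A,w_{A'}\rangle=\delta^A_{A'}$. Put $\Pi f=\sum_A\langle Z^A,f\rangle w_A$. There is an operator $S$ with the following properties for all $s\in\mathbb R$.*

1. **Right inverse.** *$S:H^s_D\to H^{s+2}_D\times H^{s+1}_D$ is bounded, and $PS=I-\Pi$.*
2. **Leading part.** *$S=S_0+S_1$, where $S_0$ is pseudodifferential of orders $(-2,-1)$ and preserves support in $D$, and $S_1:H^s_D\to H^{s+3}_D\times H^{s+2}_D$ is bounded.*

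*Proof.* Cover $D$ by finitely many open sets that meet its interior in coordinate balls or half-balls $U_i$. With a subordinate partition of unity, put $S_0f=\sum S_{U_i}(\chi_if)$. Then $PS_0=I-R$, where $R:H^s_D\to H^{s+1}_D$ for all $s$.

The operator $I-R$ is Fredholm of index zero on each $H^s_D$. Since $R$ gains a derivative, its kernel lies in $C^\infty_D$ and the kernel of its transpose lies in $C^\infty(D)$. Neither depends on $s$. We can therefore choose a finite-rank operator $R_1$, continuous from every $H^s_D$ to $C^\infty_D$, such that $I-R+R_1$ is invertible on every $H^s_D$. Write the inverse as $I+R_2$. Then $R_2=(R-R_1)(I+R_2)$ gains a derivative, and
$$
PS_0(I+R_2)f=f-\sum_a\langle\zeta_a,f\rangle r_a\tag{4.1}
$$
for finitely many $\zeta_a\in C^\infty(D)$ and $r_a\in C^\infty_D$.

By (4.1), any linear functional on $C^\infty_D$ that annihilates $PC^\infty_D$ is represented by an element of the span of the $\zeta_a$. That element is a KID. Conversely, every KID gives such a functional. Hence $\mathcal K(D)$ is finite dimensional, and $PC^\infty_D$ is its annihilator in $C^\infty_D$.

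By Lemma 2.1, restriction to $B$ is injective on $\mathcal K(D)$, so the $w_A$ exist. Choose $u_a\in C^\infty_D$ with $Pu_a=r_a-\Pi r_a$, and set
$$
Sf=S_0(I+R_2)f+\sum_a\langle\zeta_a,f\rangle u_a .
$$
Then $f-PSf$ lies in the range of $\Pi$. Since $\Pi P=0$, it equals $\Pi f$. ∎

We identify the range of $\Pi$ with $\mathcal K(D)^*$.

### 4.2. The nonlinear equation

Fix an integer $s_0>n/2+1$.

**Proposition 4.3** (Correction modulo the cokernel). *Let $D,S,\Pi$ be as above. Let $z(p)$ be a smooth family of data sets, and $f(p)\in C^\infty_D$ a smooth family, for $p$ near a compact set $\mathcal P_0\subset\mathbb R^d$. Assume that $z=x_0$ and $f=0$ on $\mathcal P_0$. Then, for $p$ near $\mathcal P_0$, there is a smooth family $F(p)\in C^\infty_D$ such that $z+SF$ is a data set and*
$$
\Phi(z+SF)=\Phi(z)-f-\Pi F,\qquad \|F+f\|_{H^{s_0}}\le C\operatorname{dist}(p,\mathcal P_0)\,\|f\|_{H^{s_0}}.\tag{4.2}
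$$

In particular, $F$ vanishes wherever $f$ does, and to at least the same order in the parameters.

*Proof.* For integers $s\ge s_0$, the map
$$
G(p,F)=\Phi(z+SF)-\Phi(z)+\Pi F+f
$$
is smooth in $p$ and $F\in H^s_D$, with values in $H^s_D$, as long as the metric is positive. We have $G(p,0)=f$, and $\partial_FG=PS+\Pi=I$ on $\mathcal P_0\times\{0\}$. The implicit function theorem in $H^{s_0}_D$ gives a unique small solution $F(p)$ of $G=0$. It satisfies (4.2), and $\partial_FG$ is invertible there. It remains to prove smoothness on a neighborhood of $\mathcal P_0$ independent of $s$.

Write $SF=(h,\kappa)$. Let $T_0$ be the order zero operator obtained by applying $(\nabla^2,\nabla)$ to $S_0$. The map $\Phi$ is affine in $(\nabla^2g,\nabla k)$, and the coefficients of these terms depend only on $g$. Therefore
$$
G(p,F)=F+aT_0F+r(p,F).\tag{4.3}
$$
Here $a$ is the difference between those coefficients at $z+SF$ and at $x_0$. The term $r$ collects $f$, the contribution of $S_1$, and a smooth function of $(p,h,\nabla h,\kappa)$ and the point. If $F\in H^s_D$, then $a\in H^{s+2}$ near $D$ and $r\in H^{s+1}_D$. Shrink the parameter neighborhood once, so that $aT_0$ has norm at most $\frac12$ on $L^2_D$.

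Suppose that $F\in H^s_D$. We claim that $I+aT_0$ is invertible on $H^j_D$ for $0\le j\le s+1$. For a smooth vector field $Y$, the commutator
$$
[\nabla_Y,aT_0]=(\nabla_Ya)T_0+a[\nabla_Y,T_0]
$$
is bounded on $H^j_D$ for $0\le j\le s$. Induction on $j$ gives
$$
\|u\|_{H^j}\le C_j\|(I+\theta aT_0)u\|_{H^j},\qquad u\in H^j_D,\quad 0\le\theta\le1,\quad j\le s+1 .
$$
The method of continuity proves the claim. By (4.3) and uniqueness in $L^2_D$, we get $F\in H^{s+1}_D$. Thus $F(p)\in C^\infty_D$.

On each $H^s_D$, the derivative $\partial_FG(p,F(p))$ is a compact perturbation of $I+aT_0$. It is injective, because it is so on $H^{s_0}_D$, and is therefore invertible. The implicit function theorem in $H^s_D$ and uniqueness in $H^{s_0}_D$ show that $p\mapsto F(p)$ is smooth into every $H^s_D$. ∎

## 5. From approximate curves to exact curves

Choose an exhaustion $K=K_0\subset K_1\subset\cdots$ by full sets, each in the interior of the next.

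### 5.1. Solving near $\lambda=0$

**Proposition 5.1.** *Under the hypotheses of Theorem 1.2, there is a smooth family of data sets $z=z_0+O(\lambda^q)$, equal to $z_0$ on $K$, such that $\Phi(z(\lambda))$ vanishes on any given compact set for all sufficiently small $\lambda$.*

*Proof.* Suppose that $z_j=z_0+O(\lambda^q)$ has been constructed, and that $\Phi(z_j)$ vanishes on a fixed neighborhood of $K_j$ for small $\lambda$. Let $\chi\in C_c^\infty(\Sigma)$ equal $1$ near $K_{j+1}$. For small $\lambda$, the field $f=\chi\Phi(z_j)=O(\lambda^q)$ is supported in a fixed compact subset of $\Sigma\setminus K_j$.

Since $K_j$ is full, there is an open set $B\Subset\Sigma\setminus K_{j+1}$ meeting every component of $\Sigma\setminus K_j$. Choose a shell $D$ around $K_j$ containing $B$ and the support of $f$. Proposition 4.3 gives $F=O(\lambda^q)$ with
$$
\Phi(z_j+SF)=(1-\chi)\Phi(z_j)-\Pi F .
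$$
The right side vanishes near $K_{j+1}$. Put $z_{j+1}=z_j+\zeta(\lambda)SF$, where $0\le\zeta\le1$ equals $1$ near $0$ and has small support.

We have $z_{j+1}=z_j$ near $K_j$. Thus the sequence is eventually constant on each compact set, and its limit $z$ has the stated properties. ∎

The next lemma reduces Theorems 1.2 and 1.3 to modifying $z$ far away.

**Lemma 5.2** (Diagonal construction). *Suppose that for each $j\ge1$ there is a smooth family $Y_j(\lambda,\theta)$ of vacuum data on $\Sigma$, defined for $0<|\lambda|<\epsilon_j$ and $0\le\theta\le1$, with*
$$
Y_j(\lambda,\theta)=z(\lambda)\ \text{ on }K_j,\qquad Y_j(\lambda,1)=Y_{j+1}(\lambda,0)\ \text{ for small }\lambda .
$$
*Then Theorem 1.2 holds, and each $x(\lambda)$ with $\lambda\neq0$ is one of the $Y_j(\lambda,\theta)$.*

*Proof.* Let $\delta_j\downarrow0$ sufficiently fast. For $\delta_{j+1}\le|\lambda|\le\delta_j$, put $x(\lambda)=Y_j(\lambda,\theta_j(|\lambda|))$, where the smooth function $\theta_j$ equals $0$ near $\delta_j$ and $1$ near $\delta_{j+1}$. Put $x(0)=x_0$. The family is smooth for $\lambda\ne0$. It equals $z$ on $K_j$ for $|\lambda|\le\delta_j$, hence on a neighborhood of $\{0\}\times\Sigma$. ∎

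### 5.2. Self-embeddings and the proof of Theorem 1.2

**Lemma 5.3.** *Let $L$ be full. There is a smooth family of open embeddings $\varphi_\theta:\Sigma\to\Sigma$, $0\le\theta\le1$, equal to the identity near $L$, with $\varphi_0=\mathrm{id}$, such that $\varphi_1(\Sigma)$ omits a nonempty open subset of each component of $\Sigma\setminus L$.*

*Proof.* Each component contains a ray properly embedded in $\Sigma$. Thicken it to a closed tube with coordinates $(y,r)$, where $y\in\mathbb R^{n-1}$, $|y|\le1$ and $r\ge0$. Choose a smooth $b(y,r)\ge0$ that vanishes if $|y|\ge\frac12$ or $r\le1$, and equals $1$ if $|y|\le\frac14$ and $r\ge2$. On each tube, put
$$
\varphi_\theta(y,r)=\Big(y,\ \int_0^r\frac{ds}{1+\theta\, b(y,s)s^2}\Big),
$$
and extend by the identity. These maps are injective local diffeomorphisms. The image of $\varphi_1$ omits $\{|y|<\frac14,\ r>3\}$. ∎

*Proof of Theorem 1.2.* Apply Lemma 5.3 to $K_j$. We obtain $\varphi^j_\theta$ and an open set $B_j\Subset\Sigma\setminus K_j$ that meets each component of $\Sigma\setminus K_j$ and is omitted by $\varphi^j_1$. After passing to a subsequence of the exhaustion, we may assume that $B_j\subset K_{j+1}$. All families below are defined for small $\lambda$, depending on $j$.

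*Step 1: Cutting off.* Let $0\le\chi_j\le1$ have compact support and equal $1$ near $K_j$. Put $\tilde x=x_0+\chi_j(z-x_0)$. By Proposition 5.1, $f=\Phi(\tilde x)$ is supported in a fixed compact subset of $\Sigma\setminus K_j$. Apply Proposition 4.3 on a shell around $K_j$, with $B=B_j$. The result is a family $X_j(\lambda)$ through $x_0$. It equals $z$ near $K_j$ and $x_0$ outside a fixed compact set, and $\Phi(X_j)$ is supported in $B_j$.

*Step 2: Joining consecutive cutoffs.* Now put
$$
\tilde x=(1-\theta)X_j+\theta X_{j+1},\qquad f=\Phi(\tilde x)-(1-\theta)\Phi(X_j)-\theta\Phi(X_{j+1}).
$$
Again $f$ is supported in a fixed compact subset of $\Sigma\setminus K_j$. It vanishes if $\lambda=0$ or $\theta\in\{0,1\}$. Apply Proposition 4.3 on a shell around $K_j$, with $B=B_j$ and $\mathcal P_0=\{0\}\times[0,1]$. We obtain a path $X_{j,\theta}$ from $X_j$ to $X_{j+1}$ that equals $z$ on $K_j$, with $\Phi(X_{j,\theta})$ supported in $B_j\cup B_{j+1}$.

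*Step 3: Pulling back.* Consider the three consecutive paths
$$
(\varphi^{j+1}_\theta\circ\varphi^j_1)^*X_j,\qquad
(\varphi^{j+1}_1\circ\varphi^j_1)^*X_{j,\theta},\qquad
(\varphi^{j+1}_1\circ\varphi^j_{1-\theta})^*X_{j+1}.
$$
The map $\varphi^{j+1}_\theta$ is injective and fixes $B_j$ pointwise, so the first two embeddings omit $B_j$. The last two omit $B_{j+1}$. Since $\Phi$ commutes with pullback, all three paths consist of vacuum data on $\Sigma$. They equal $z$ on $K_j$.

Their smooth concatenation $Y_j$ runs from $(\varphi^j_1)^*X_j$ to $(\varphi^{j+1}_1)^*X_{j+1}$. Lemma 5.2 completes the proof. ∎

## 6. From (IM) to prescribed behavior at infinity

For a domain $D$ and $v,v'\in C^\infty_D$, define $\mathcal Q(v,v')\in\mathcal K(D)^*$ by $Z\mapsto\langle Z,Q(v,v')\rangle$. For an interior point $y$ of $D$ and a unit covector $\xi$ at $y$, define
$$
\ell_{y,\xi}(N,X)=N(y)+\xi(X(y)).
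$$
A KID is causal on $D$ exactly when all the $\ell_{y,\xi}$ are nonnegative on it.

### 6.1. The charges of gravitational waves

**Lemma 6.1.** *Given $y,\xi$, finitely many $v_i\in C^\infty_D$, and $\epsilon>0$, there is $v\in C^\infty_D$ with*
$$
Pv=0,\qquad \big|\tfrac12\mathcal Q(v,v)+\ell_{y,\xi}\big|<\epsilon,\qquad |\mathcal Q(v,v_i)|<\epsilon\ \text{ for all }i.
$$

*Proof.* Near $y$, choose a function $\phi$ with $d\phi(y)=\xi$ and a symmetric tensor $e$ with $|e|=1$, $\operatorname{tr}e=0$ and $e(\nabla\phi,\cdot)=0$. This is possible because $n\ge3$. For $a$ smooth and supported near $y$, put
$$
v^0_\omega=(h,\kappa)=\big(\omega^{-1}a\sin(\omega\phi)\,e,\ \tfrac12a|d\phi|\cos(\omega\phi)\,e\big).
$$
As $\omega\to\infty$, this tends weakly to zero in $H^1_D\times L^2_D$. By (2.2), the terms of order $\omega$ in $Pv^0_\omega$ vanish. Hence $Pv^0_\omega\to0$ weakly in $L^2_D$ and strongly in $H^{-1}_D$. Set $v_\omega=v^0_\omega-SPv^0_\omega$. Then $Pv_\omega=\Pi Pv^0_\omega=0$, and $v_\omega-v^0_\omega\to0$ in $H^1_D\times L^2_D$.

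In coordinates, with $\pi=k-g\operatorname{tr}_gk$, we have
$$
R_g=\partial_i\big(g^{jl}\Gamma^i_{jl}-g^{ij}\Gamma^l_{lj}\big)+\mathcal R_g(\partial g),\qquad
J_i=\partial_j\pi^j_i+\tfrac12g^{ab}\partial_jg_{ab}\,\pi^j_i-\tfrac12\partial_ig_{ab}\,\pi^{ab}.\tag{6.1}
$$
Here $\mathcal R_g$ is a quadratic form, invariant under linear changes of coordinates. Integrating the divergences by parts shows that $\mathcal Q$ is bounded on $H^1_D\times L^2_D$. Thus $\mathcal Q(v_\omega,v_i)\to0$, and we may compute the limit of $\mathcal Q(v_\omega,v_\omega)$ using $v^0_\omega$.

For a metric $dr^2+\gamma(r)$ whose coefficients depend only on $r$, put $A=\frac12\gamma'$. Then $R=-2(\operatorname{tr}A)'-(\operatorname{tr}A)^2-|A|^2$, and the first term is the divergence in (6.1). It follows that $\mathcal R_{g_0}(d\phi\otimes e)=-\frac14|d\phi|^2$.

Now expand (6.1) to second order in $v^0_\omega$. Since $h=O(\omega^{-1})$, while $\partial h$ and $\kappa$ are bounded, all terms with an undifferentiated factor $h$ tend to zero as distributions. This includes the divergence terms. What remains of $\frac12Q(v^0_\omega,v^0_\omega)$ is
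$$
-\tfrac14a^2\cos^2(\omega\phi)\,|d\phi|\,\big(|d\phi|,\ d\phi\big)+o(1).
$$
Therefore
$$
\tfrac12\mathcal Q(v_\omega,v_\omega)(N,X)\longrightarrow-\tfrac18\int a^2|d\phi|\big(N|d\phi|+d\phi(X)\big)\,dV_{g_0}.
$$
Choose $a$ concentrated near $y$ with $\int a^2=8$, and then take $\omega$ large. ∎

**Lemma 6.2** (A regular zero). *Suppose that $\ell\in\mathcal K(D)^*$ is positive on every nonzero causal KID. Then there are a finite-dimensional space $\mathcal V\subset C^\infty_D\cap\ker P$ and $v\in\mathcal V$ such that*
$$
\ell+\tfrac12\mathcal Q(v,v)=0,\qquad \mathcal Q(v,\cdot):\mathcal V\to\mathcal K(D)^*\ \text{ is onto}.
$$

*Proof.* If $\mathcal K(D)=0$, take $v=0$. Otherwise, let $\Gamma$ be the convex cone generated by the $\ell_{y,\xi}$. If $\ell$ were not interior to $\Gamma$, a separating hyperplane would give a nonzero causal KID $Z$ with $\ell(Z)\le0$. Hence $\ell$ is interior, and we can write $\ell=\sum\bar c_i^{\,2}\ell_{y_i,\xi_i}$ with all $\bar c_i>0$ and with the $\ell_{y_i,\xi_i}$ spanning $\mathcal K(D)^*$.

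The map $c\mapsto\ell-\sum c_i^2\ell_{y_i,\xi_i}$ vanishes at $\bar c$, and its differential there is onto. Choosing $v_1,v_2,\dots$ successively by Lemma 6.1, we make the coefficients of
$$
c\longmapsto\ell+\tfrac12\mathcal Q\Big(\sum c_iv_i,\sum c_iv_i\Big)
$$
as close as we wish to those of that map. The new map then also has a zero with surjective differential. Take $\mathcal V=\operatorname{span}\{v_i\}$ and $v=\sum c_iv_i$ at this zero. ∎

### 6.2. Correction at second order

**Lemma 6.3.** *Let $\mathcal V\subset C^\infty_D\cap\ker P$ be finite dimensional. Let $\tilde x(t,\theta)=x_0+tv_\theta+O(t^2)$ be a smooth family of data sets, for $\theta$ near $[0,1]$, with $v_\theta\in\mathcal V$. Assume that $\Phi(\tilde x)=O(t^3)$ is supported in $D$, and that $L_\theta=\mathcal Q(v_\theta,\cdot)$ maps $\mathcal V$ onto $\mathcal K(D)^*$.*

*Then, for small $t$, there is a smooth family of vacuum data $\tilde x+O(t^2)$ that equals $\tilde x$ outside $D$. It equals $\tilde x$ everywhere for those $\theta$ at which $\Phi(\tilde x(\cdot,\theta))\equiv0$.*

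*Proof.* Fix inner products on $\mathcal V$ and $\mathcal K(D)^*$. For $c$ in a large closed ball in $\mathcal K(D)^*$, put $\hat x=\tilde x+t^2L_\theta^*c$ and $f=\Phi(\hat x)$. Since $PL_\theta^*c=0$,
$$
f=t^3\big(f_3(\theta)+Q(v_\theta,L_\theta^*c)\big)+O(t^4),
$$
where $f_3$ is the third Taylor coefficient of $\Phi(\tilde x)$. Apply Proposition 4.3 with parameters $(t,\theta,c)$ and $\mathcal P_0=\{t=0\}$. We get $\Phi(\hat x+SF)=-\Pi F$ and $F=-f+O(t^4)$. Thus
$$
-t^{-3}\Pi F=\Pi f_3(\theta)+L_\theta L_\theta^*c+O(t)
$$
is smooth across $t=0$. The matrices $L_\theta L_\theta^*$ are uniformly invertible. If the ball is large enough, then for small $t$ this function has a unique zero $c(t,\theta)$ in the ball, depending smoothly on $(t,\theta)$. The family $\hat x+SF$ at $c(t,\theta)$ is vacuum.

If $\Phi(\tilde x(\cdot,\theta))\equiv0$, then $c=0$ gives $f=0$ and $F=0$. The last assertion follows by uniqueness. ∎

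### 6.3. Proof of Theorem 1.3

We use the family $z$ from Proposition 5.1, and we may assume that $K_1\supset K_*$. Let $0\le\chi_j\le1$ have compact support and equal $1$ near $K_j$.

*Step 1: Choosing the shells.* Let $E$ be a component of $\Sigma\setminus K_j$. Exhaust it by connected domains $D_i$. By Lemma 2.1, the dimensions of $\mathcal K(D_i)$ are nonincreasing. Hence, for large $i$, every KID on $D_i$ extends uniquely to $E$. In this fixed finite-dimensional space, the closed cones
$$
\{Z:\ Z\text{ is causal on }D_i,\ \mathfrak c_E(Z)\le0\}
$$
decrease, and their intersection is $\{0\}$ by (IM). By compactness of the unit sphere, they equal $\{0\}$ for large $i$.

Doing this in every component, we obtain a shell $A_j$ around $K_j$ whose interior contains the closure of $\{0<\chi_j<1\}$, and on which
$$
\ell_j(Z)=\langle Z,f_j\rangle,\qquad f_j:=P\big((1-\chi_j)m'(0)\big)\in C^\infty_{A_j},
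$$
is positive for every nonzero causal KID. After passing to a subsequence, $A_j\subset K_{j+1}$, so the shells are disjoint. Let $v_j\in\mathcal V_j$ be given by Lemma 6.2 for $A_j$ and $\ell_j$.

*Step 2: Gluing across one shell.* With $S$ the solution operator on $A_j$, put
$$
\tilde x=\chi_j\,z(t^3)+(1-\chi_j)\,m(t^2)+tv_j-t^2S\big(f_j+\tfrac12Q(v_j,v_j)\big).
$$
For small $t$, this is vacuum outside $A_j$. By (2.1), the coefficient of $t$ in $\Phi(\tilde x)$ is $Pv_j=0$. The coefficient of $t^2$ is $\Pi(f_j+\frac12Q(v_j,v_j))=0$. Lemma 6.3 gives vacuum data
$$
X_j(t)=x_0+tv_j+t^2w_j+O(t^3)
$$
that equal $z(t^3)$ near $K_j$ and $m(t^2)$ outside a fixed compact set. In particular, $Pw_j+\frac12Q(v_j,v_j)=0$.

*Step 3: Passing to the next shell.* Put $\alpha=\cos\frac{\pi\theta}2$ and $\beta=\sin\frac{\pi\theta}2$, and define
$$
\tilde x=\alpha^2X_j+\beta^2X_{j+1}+t(\alpha-\alpha^2)v_j+t(\beta-\beta^2)v_{j+1}.
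$$
This runs from $X_j$ to $X_{j+1}$. It equals $z(t^3)$ near $K_j$ and $m(t^2)$ outside a fixed compact set. Hence $\Phi(\tilde x)$ is supported in a shell $D\supset A_j\cup A_{j+1}$ around $K_j$. Moreover,
$$
\tilde x=x_0+t(\alpha v_j+\beta v_{j+1})+t^2(\alpha^2w_j+\beta^2w_{j+1})+O(t^3).
$$
The supports of $v_j$ and $v_{j+1}$ are disjoint, so (2.1) gives $\Phi(\tilde x)=O(t^3)$.

Every component of $D$ contains components of both $A_j$ and $A_{j+1}$. By Lemma 2.1, a nonzero $Z\in\mathcal K(D)$ therefore has nonzero restriction to each of these shells. The functional $\langle Z,Q(\alpha v_j+\beta v_{j+1},\cdot)\rangle$ is then nonzero on $\mathcal V_j$ if $\alpha\ne0$, and on $\mathcal V_{j+1}$ if $\beta\ne0$. This is the surjectivity required in Lemma 6.3, with $\mathcal V=\mathcal V_j\oplus\mathcal V_{j+1}$.

We obtain a path of vacuum data from $X_j(t)$ to $X_{j+1}(t)$, equal to $z(t^3)$ on $K_j$ and to $m(t^2)$ outside a compact set. Substitute $t=\lambda^{1/3}$, which is smooth for $\lambda\neq0$, and apply Lemma 5.2. ∎

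## 7. From initial data to spacetimes

*Proof of Theorem 1.1(1).* By [BS], we may write $M=\mathbb R_t\times\Sigma$ with spacelike Cauchy slices, and with $dt$ and $\partial_t$ timelike. We identify $\Sigma$ with $\{t=0\}$.

*Step 1: A reference family.* Cut off $\mathbf g+\lambda\mathbf h$ to $\mathbf g$ outside a small neighborhood of $\{0\}\times M$, so that it is Lorentzian with $dt$ timelike. The induced data $z_0(\lambda)$ on $\Sigma$ satisfy $\Phi(z_0)=O(\lambda^2)$. Theorem 1.2 gives vacuum data $x(\lambda)=z_0(\lambda)+O(\lambda^2)$ for $\lambda$ in an open interval $I\ni0$. Consider the closed set
$$
\mathcal C=(\{0\}\times M)\cup(I\times\Sigma)\subset I\times M .
$$

Write the cut-off family in terms of lapse, shift and spatial metric. Cut off the shift further, away from $\lambda=0$, so that along $I\times\Sigma$ its length in the metric of $x(\lambda)$ is less than the lapse. Then add to the spatial metric the unique term affine in $t$ that makes the induced data equal to $x(\lambda)$. This term is $O(\lambda^2)$. We obtain a family
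$$
\bar{\mathbf g}_\lambda=\mathbf g+\lambda\mathbf h+O(\lambda^2)
$$
that induces $x(\lambda)$. Near $\mathcal C$, it is Lorentzian with $dt$ and $\partial_t$ timelike.

*Step 2: Evolution.* Consider the quasilinear wave system
$$
\operatorname{Ric}(\mathbf g')-\tfrac{2\Lambda}{n-1}\mathbf g'-\tfrac12\mathcal L_W\mathbf g'=0,\qquad
W^a=\mathbf g'^{\,bc}\big(\Gamma(\mathbf g')-\Gamma(\bar{\mathbf g}_\lambda)\big)^a_{bc},
$$
with the $1$-jet of $\bar{\mathbf g}_\lambda$ as Cauchy data on $\Sigma$. We use the following standard facts; see [CB, Chapter VI] and [Ri, Chapters 9, 14, 15].

- *Local existence.* Near each point of $I\times\Sigma$ there is a jointly smooth solution, and its germ is unique.
- *Cauchy stability.* Let $L\subset M$ be compact and contain all causal curves from its points to $\Sigma$. Near $\{0\}\times L$ there is a jointly smooth solution equal to $\mathbf g$ at $\lambda=0$, and its germ along this set is unique.
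- *Propagation of the gauge.* Since the constraints hold, $W=0$ for these germs.

The sets $L$ exhaust $M$. By uniqueness, the germs are compatible along $\mathcal C$. Compatible germs along a closed subset of a manifold come from one section on a neighborhood. We thus have a smooth family $\mathbf g'_\lambda$ of vacuum metrics on an open set $\mathcal O\supset\mathcal C$. Shrink $\mathcal O$ so that $dt$ and $\partial_t$ are timelike.

The family $\bar{\mathbf g}_\lambda$ solves the same system up to $O(\lambda^2)$. Hence $\partial_\lambda(\mathbf g'_\lambda-\bar{\mathbf g}_\lambda)|_{\lambda=0}$ solves a homogeneous linear wave system with zero data, and vanishes. Therefore $\mathbf g'_\lambda=\mathbf g+\lambda\mathbf h+O(\lambda^2)$.

*Step 3: Returning to $M$.* In each slice $(\mathcal O_\lambda,\mathbf g'_\lambda)$, the hypersurface $\Sigma$ is closed, spacelike and acausal. Its domain of dependence $\mathcal O'_\lambda$ is open and globally hyperbolic [ON, Chapter 14]. It meets each $t$-line in an interval containing $0$, and $\mathcal O'_0=M$.

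The union $\mathcal O'$ of these sets is open in $I\times M$. Indeed, for $p\in\mathcal O'_{\lambda}$, the causal curves from $p$ to $\Sigma$ fill a compact set. Let $L\subset\mathcal O_\lambda$ be a compact neighborhood of it. If points $(\lambda_i,p_i)\notin\mathcal O'$ converged to $(\lambda,p)$, there would be $\mathbf g'_{\lambda_i}$-causal curves from $p_i$, directed toward $\Sigma$, that reach $\partial L$ before $\Sigma$. Parametrized by $t$, they are uniformly Lipschitz. A limit curve contradicts the choice of $L$.

Choose a smooth $\zeta:I\times M\to[0,1]$ that is positive exactly on $\mathcal O'$ and equals $1$ near $\mathcal C$. Let $\Psi_\lambda(t,y)$ be the time-$t$ flow of $\zeta(\lambda,\cdot)\partial_t$ from $(0,y)$. Then $\Psi_\lambda:M\to\mathcal O'_\lambda$ is a diffeomorphism, and $\Psi$ is the identity near $\{0\}\times M$. The metrics $\mathbf g_\lambda=\Psi_\lambda^*\mathbf g'_\lambda$ have the required properties. ∎

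*Proof of Theorem 1.1(2).* We recall the classical argument, to confirm it for all $n\ge3$ and $\Lambda$. Let $\Sigma$ be compact and take $D=\Sigma$. Killing fields correspond bijectively to KIDs [Mo]. If there are none, then $\Pi=0$, and Proposition 4.3 replaces Theorem 1.2 in the proof above.

If $Z\ne0$ is a KID, then some $\ell_{y,\xi}(Z)$ is nonzero. Lemma 6.1 gives $v\in\ker P$ with $\langle Z,Q(v,v)\rangle\ne0$. By (2.1), $v$ is not tangent to a curve of vacuum data. Solving the linearized Cauchy problem with data $v$ gives the required $\mathbf h$. ∎

## Appendix A. Examples with complete initial data

### A.1. Proof of Corollary 1.4

In case (1), condition (IM) is vacuous for $m(s)\equiv x_0$.

In case (2), we define $m$ separately in each end and cut it off to $x_0$ in a fixed compact region. We take $K_*$ large enough to contain that region and to separate the ends. For $\Lambda=0$ and any function $\psi$, the conformal transformation formulas give
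$$
P(2\psi g_0,\psi k_0)=(n-1)\big(-\Delta\psi,\ k_0(\nabla\psi,\cdot)\big).\tag{A.1}
$$
If $Z=(N,X)$ is a KID and $d\psi$ has compact support, it follows that
$$
\langle Z,P(2\psi g_0,\psi k_0)\rangle=(n-1)\int\big\langle\nabla N+k_0(X,\cdot),\nabla\psi\big\rangle .
$$
Compactly supported $\psi$ show that $\nabla N+k_0(X,\cdot)$ is divergence free. Taking $\psi=1-\chi$ shows that the vacuum family $(e^{\pm2s}g_0,e^{\pm s}k_0)$ has charge $\pm(n-1)$ times the Komar integral.

The germs at infinity of nonzero causal KIDs in an end form a convex set. If the Komar integral never vanishes on this set, it has constant sign there, and we use the scaling with that sign.

In a Euclidean end, use the Schwarzschild family $\big((1+s|y|^{2-n})^{4/(n-2)}\delta,0\big)$. The function $N$ of a KID is affine. For a nonzero causal KID, it is therefore a positive constant. By (A.1), the charge is $2(n-1)|\mathbb S^{n-1}|N>0$.

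Thus (IM) holds. All the $m(s)$ are complete, and Theorem 1.3 applies. ∎

### A.2. Proof of Theorem 1.5

Here $\Lambda=0$. We recall Witten's inequality [PT], [Le, Chapter 8]. A data set on a spin manifold has a Hermitian spinor bundle with a connection $\tilde\nabla$ and a formally self-adjoint Dirac-type operator $\mathcal D$. These are the usual Riemannian ones where $k=0$. For compactly supported Lipschitz spinors,
$$
\int|\tilde\nabla\psi|^2+\tfrac12(\mu-|J|)|\psi|^2\le\int|\mathcal D\psi|^2,\tag{A.2}
$$
where norms and integrals refer to the given data.

**Lemma A.1.** *Consider complete data on $\mathbb R\times\mathbb T^{n-1}$ that are a flat product with $k=0$ for $r\ge3$. If $\mu\ge|J|$ everywhere, then $\mu=|J|$ everywhere.*

*Proof.* Suppose that $\mu>|J|$ somewhere. Use the spin structure for which the flat end has nonzero constant spinors. Let $\delta>0$ be smaller than every nonzero Fourier frequency of the torus in that end. Choose a smooth $\rho\ge1$ with $\rho=1$ for $r\le0$ and $\rho=e^{\delta r}$ for $r\ge3$.

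Inequality (A.2) extends to smooth spinors that are square integrable on $\{r\le3\}$ and bounded in $L^2$ on the tori $r=\text{const}\ge3$. To see this, use completeness to choose cutoffs $\chi_R$ equal to $1$ on the ball of radius $R$, supported in the ball of radius $2R$, with $|d\chi_R|\le R^{-1}$. Then $\int|d\chi_R|^2|\psi|^2=O(R^{-1})$.

We claim that $\rho\,\mathcal D(C_c^\infty)$ is dense in $L^2$. An element of its orthogonal complement has the form $\rho^{-1}\xi$, where $\xi$ is smooth and $\mathcal D\xi=0$. On the flat end, the zero Fourier mode of $\xi$ is constant. The other modes decay, because $\rho^{-1}\xi\in L^2$ excludes the growing ones. So (A.2) applies to $\xi$. It gives $\tilde\nabla\xi=0$, and $\xi=0$ where $\mu>|J|$. Hence $\xi=0$, which proves the claim.

Let $\psi_0$ vanish for $r\le0$ and equal a constant spinor $\eta\neq0$ for $r\ge3$. By the claim, there are $\psi_i\in\psi_0+C_c^\infty$ with $\|\rho\,\mathcal D\psi_i\|_{L^2}\to0$. By (A.2), $\tilde\nabla\psi_i\to0$ in $L^2$, and $\psi_i\to0$ in $L^2$ on an open set. The Poincaré inequality on connected domains gives $\psi_i\to0$ in $L^2_{\rm loc}$.

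On the flat end, the torus average $\bar\psi_i(r)$ satisfies $|\partial_r\bar\psi_i|=|\overline{\mathcal D\psi_i}|$, and it equals $\eta$ for large $r$. By Cauchy–Schwarz,
$$
\sup_{r\ge3}|\bar\psi_i(r)-\eta|\le C\|\rho\,\mathcal D\psi_i\|_{L^2}\longrightarrow0 .
$$
This is a contradiction. ∎

*Proof of Theorem 1.5.* For a function $c(r)$, we have
$$
P(2c\gamma,0)=(-(n-1)c'',0).\tag{A.3}
$$
In particular, $Pv=0$. Reflecting $r$ and $\lambda$ if necessary, it suffices to treat $\lambda>0$.

Choose a smooth $\beta(r)\geq 0$ of integral $1$ that is positive exactly on $(0,3)$ and increasing on $(0,1)$. Let $b''=-\beta$, with $b=r$ for $r\le0$. Then $b$ is constant for $r\ge3$, and
$$
|b-r|+|b'-1|\le2\beta\quad\text{on }[0,1].\tag{A.4}
$$
For a function $c(r)$, put
$$
y_c(\lambda)=\big(dr^2+u^{4/n}\gamma,\ 0\big),\qquad u=1+\tfrac n2\lambda c .
$$
Then $y_c=x_0+\lambda(2c\gamma,0)+O(\lambda^2)$, and its scalar curvature is $-\frac{4(n-1)}n\,u''/u$.

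Let $\chi(r)$ equal $1$ for $r\le1$ and $0$ for $r\ge2$. Define $x^*=x(\lambda)$ for $r\le0$, and
$$
x^*=y_b+\chi\,\big(x(\lambda)-y_r\big)\quad\text{for }r\ge0 .
$$
This is a smooth data set for small $\lambda$. We claim that, uniformly on $0\le r\le2$,
$$
\big|\Phi(x^*)-\big((n-1)\lambda\beta,\,0\big)\big|\le C\lambda^2\beta .\tag{A.5}
$$

On $[1,2]$, the function $\beta$ is bounded below and $x^*=x_0+\lambda(2b\gamma,0)+O(\lambda^2)$, so (A.3) applies. On $[0,1]$, we have $x^*=x(\lambda)+(y_b-y_r)$. By (A.4), the $2$-jet of $y_b-y_r$ has size at most $C\lambda\beta$, and differs from that of $\lambda(2(b-r)\gamma,0)$ by at most $C\lambda^2\beta$. Expanding $\Phi$ about the vacuum data $x(\lambda)=x_0+O(\lambda)$ gives (A.5).

For $r\ge2$, we have $x^*=y_b$, so $\mu\ge0$ and $J=0$. Thus, for small $\lambda>0$, the data $x^*$ satisfy $\mu\ge|J|$ everywhere, with strict inequality on $0<r<2$. They are a flat product for $r\ge3$. If $x(\lambda)$ were complete, then $x^*$ would be complete, contradicting Lemma A.1. ∎
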